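\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\bE}{\mathbf E}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\ind}{\mathbf 1}
\newcommand{\cAi}{c_{\mathrm{Ai}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bulk}{Z_{\mathrm{bulk}}}
\newcommand{\tip}{Z_{\mathrm{tip}}}

\title[Sharp asymptotics for the $N$-BBM]{Sharp asymptotics for the time-inhomogeneous $N$-particle branching Brownian motion}
\author{Claude}
\date{Autonomous unpublished manuscript}

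\begin{document}
\begin{abstract}
We study the maximum at time $T$ of the $N$-particle branching Brownian motion ($N$-BBM) with time-dependent variance. Legrand and Maillard found its second-order term for $1\ll\log N\ll T$, with a transition at $\log N\asymp T^{1/3}$. We sharpen their theorem in each regime and extend it to exponentially large populations. In the critical regime, started from one particle, the maximum is tight around an explicit centering. In the sub-critical regime we identify the next term. In particular, the speed of the homogeneous $N$-BBM is
\[
1-\frac{\pi^2}{2\log^2N}+\frac{3\pi^2\log\log N}{\log^3N}+O\Big(\frac1{\log^3N}\Big),
\]
as predicted by Brunet, Derrida, Mueller and Munier. In the super-critical regime we determine the maximum up to $o(T^{1/3})$, with no monotonicity assumption on the variance.
\end{abstract}
\maketitle

\section{Introduction and main results}

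\subsection{Branching Brownian motion and $N$-BBM}
Fix a positive function $\sigma\in C^2([0,1])$ and an integer-valued random variable $\xi\ge2$ with $\EE\xi^2<\infty$. In the \emph{branching Brownian motion} (BBM) with horizon $T$, particles diffuse independently, with variance $\sigma^2(t/T)$ per unit time. At rate $\beta_0=1/(2\EE[\xi-1])$ each particle is replaced by a number of children distributed as $\xi$. One particle thus has $e^{t/2}$ descendants on average after time $t$. The \emph{$N$-BBM} is obtained by discarding all but the $N$ highest particles after each branching. We write $\cX_t$ for its configuration at time $t$, $(\cF_t)$ for its filtration, and $L=\log N$.

Legrand and Maillard \cite[Theorem 1.1]{LM} computed $\max\cX_T$ in three regimes. Their error is $o_\PP(T/L^2)$ for $1\ll L\ll T^{1/3}$, and $o_\PP(T^{1/3})$ for $L\sim\alpha T^{1/3}$. For $T^{1/3}\ll L\ll T$ it is $o_\PP(L)$, provided that $\sigma$ is piecewise monotone. They left a conjecture for $L\asymp T$. We reduce all three errors, remove the monotonicity assumption, and prove the Brownian version of the conjecture.

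\subsection{Statement of results}
\subsubsection*{Notations}
The initial configuration $\mu$ consists of between $1$ and $N$ particles, at positions $x_1\ge x_2\ge\cdots$. Set
\[
v(1)=\int_0^1\sigma,\qquad Q(\mu)=\max_k\{x_k+\sigma(0)\log k\},\qquad a=L+3\log L.
\]
Let $\Psi(x)$ be the top eigenvalue of $\frac12\partial_y^2-xy$ on $[0,1]$ with Dirichlet conditions. Both $Q$ and $\Psi$ agree with the objects used in \cite{LM}. Let $-\mathrm a_1$ be the largest zero of the Airy function $\mathrm{Ai}$, and $\cAi=2^{-1/3}\mathrm a_1$. Our first centering is
\[
m_T=v(1)T+\frac{T}{a^2}\int_0^1\sigma\,\Psi\Big(-\frac{a^3}{T}\frac{\sigma'}{\sigma}\Big)-3\sigma(1)\log L .
\]
For the second, given $\gamma>0$ and $\eta\in[0,\gamma]$, consider the functional
\[
\cD_{\gamma,\eta}(\lambda)=\eta\lambda(0)+\gamma\int_0^1(\lambda')^++\frac12\int_0^1\Big(\lambda+\frac{\sigma^2}{\lambda}\Big)
\]
on positive absolutely continuous functions. It has a unique minimizer (Lemma~\ref{lem:var}). For $1\le k\le N$, let $\lambda$ be the minimizer for $\gamma=L/T$ and $\eta=(\log k)/T$, and put
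\[
M_T(k)=T\,\cD_{\gamma,\eta}(\lambda)-\cAi\,T^{1/3}\int_0^1\lambda^{1/3}|\lambda'|^{2/3}.
\]
Asymptotic statements hold along any sequence of triples $(N,T,\mu)$ with $N,T\to\infty$. We write $O_\PP(x)$ for a random variable whose ratio to $x$ is tight.

\subsubsection*{Main result: asymptotic of the maximum}
\begin{theorem}\label{thm:main}
$(i)$ Assume $L\le T^{2/5}$. If $\mu=\delta_0$, then
\[
\max\cX_T=m_T+O_\PP\Big(\frac{T}{L^3}+\frac{L^3}{T}\Big).
\]
For arbitrary $\mu$,
\[
\max\cX_T=Q(\mu)+m_T+O_\PP\Big(\frac{T}{L^3}+\frac{L^3}{T}+\log L\Big).
\]
When $\sigma$ is constant, $L^3/T$ may be replaced by $1$ in both formulas.

$(ii)$ Assume $T^{2/5}\le L\le AT$ for some constant $A$. For arbitrary $\mu$,
\[
\max\cX_T=\max_k\{x_k+M_T(k)\}+O_\PP(T^{1/5}).
\]
\end{theorem}

\begin{remark}
If $\mu=\delta_0$ and $L\ge T$, then with high probability no particle is ever discarded. For this initial condition the theorem therefore covers all population sizes, including $N=\infty$. The error in $(ii)$ cannot be reduced over the stated range: for $\sigma\equiv1$ and $L=T^{2/5}$ one has $M_T(1)=T$, whereas $(i)$ gives $\max\cX_T=T-(\pi^2/2+o_\PP(1))T^{1/5}$.
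\end{remark}

\subsubsection*{Complementary results}
The theorem has the following explicit forms.

\begin{corollary}\label{cor:regimes}
$(i)$ \emph{(Sub-critical regime)} If $L\le T^{1/4}$, then
\[
\max\cX_T=Q(\mu)+v(1)T\Big(1-\frac{\pi^2}{2L^2}+\frac{3\pi^2\log L}{L^3}\Big)+O_\PP\Big(\frac T{L^3}\Big).
\]
$(ii)$ \emph{(Critical regime)} Let $f(\alpha)=\alpha^{-2}\int_0^1\sigma\Psi(-\alpha^3\sigma'/\sigma)$. If $L=\alpha T^{1/3}+O(1)$ with $\alpha>0$ and $\mu=\delta_0$, then
\[
\max\cX_T=v(1)T+f(\alpha)T^{1/3}+\big(f'(\alpha)-\sigma(1)\big)\log T+O_\PP(1).
\]
$(iii)$ \emph{(Super-critical regime)} If $T^{1/3}\ll L\ll T$, then
\begin{multline*}
\max\cX_T=Q(\mu)+v(1)T+L\int_0^1(\sigma')^+-\cAi T^{1/3}\int_0^1\sigma^{1/3}|\sigma'|^{2/3}\\
+O(L^{4/3}T^{-1/3})+o_\PP(T^{1/3}).
\end{multline*}
$(iv)$ \emph{(Exponential regime)} If $L/T\to\gamma\in(0,\infty)$ and $\mu=\delta_0$, then $\max\cX_T/T$ converges in probability to
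\[
\sup\Big\{\int_0^1\nu\ :\ 0\le\frac12\int_0^u\Big(1-\frac{\nu^2}{\sigma^2}\Big)\le\gamma\ \text{ for all }u\in[0,1]\Big\}.
\]
\end{corollary}

For $\sigma\equiv1$ and fixed $N$, the limit $v_N=\lim_{T\to\infty}\max\cX_T/T$ exists and is deterministic, by the subadditivity argument of \cite{BG}; see also \cite{BT}.

\begin{corollary}\label{cor:speed}
As $N\to\infty$,
\[
v_N=1-\frac{\pi^2}{2\log^2N}+\frac{3\pi^2\log\log N}{\log^3N}+O\Big(\frac1{\log^3N}\Big).
\]
\end{corollary}

\subsection*{Organization of the paper}
Section~\ref{sec:comments} discusses earlier work and the method. Section~\ref{sec:main} reduces Theorem~\ref{thm:main} to three propositions. Sections~\ref{sec:prelim} and~\ref{sec:moments} contain estimates for the BBM between barriers. The lower and upper bounds are proved in Sections~\ref{sec:LB} and~\ref{sec:UB}, and the corollaries in Section~\ref{sec:compl}.

\section{Motivations and comments}\label{sec:comments}

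\subsection{Comparison with previous results}
The $L^{-2}$ correction to the speed was predicted by Brunet and Derrida \cite{BD} and proved for branching random walks by B\'erard and Gou\'er\'e \cite{BG}. The next term was predicted by Brunet, Derrida, Mueller and Munier \cite{BDMM}. For the noisy FKPP equation, Mueller, Mytnik and Quastel \cite{MMQ} obtained an error $O(L^{-3}\log L)$, which is the size of that term.

The closest result is due to Maillard \cite{Mai}. For the homogeneous $N$-BBM started from one particular random configuration, he proved that the quantiles, centered with the speed $(1-\pi^2/a^2)^{1/2}$, converge to a L\'evy process on the time scale $L^3$. This is finer than our result in that setting. As he points out, it leaves open longer time scales, hence the speed, and other initial conditions. To our knowledge Corollary~\ref{cor:speed} has not been proved before.

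Without selection, the Airy term of order $T^{1/3}$ was found by Maillard and Zeitouni \cite{MZ} for decreasing $\sigma$, together with the term $-\sigma(1)\log T$, and by Mallein \cite{Mal15} for branching random walks. Mallein \cite{Mal17} treated selection at the critical rate for homogeneous walks, to order $T^{1/3}$. Corollary~\ref{cor:regimes}$(iii)$ shows that increasing and decreasing stretches of $\sigma$ both pay an Airy cost. Corollary~\ref{cor:regimes}$(iv)$ is the Brownian version of \cite[Conjecture 2.3]{LM}; see also \cite{ABM}.

\subsection{Overview of the proof}
As in \cite{BBS,Mai,LM}, we compare the $N$-BBM with a BBM killed outside a strip. The width $a$ and the weights used below come from \cite{BDMM,BBS}. For $(i)$ we work on time blocks of length at most $L^3$. The aim is to lose only $O(1)$ per block when $L^3=O(T)$.

For the upper bound, we cut each trajectory at its last visit to the lower barrier. Since at most $N$ particles are alive, the remaining pieces are effectively $NL^3$ attempts to cross the strip. Each succeeds with probability of order $e^{-a}=1/(NL^3)$. Related counting arguments appear in \cite{Pem,BG}.

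For the lower bound, we apply selection inside the strip, as in the $\mathrm B^\flat$-BBM of \cite{Mai}. We do not try to control the population at all times. Instead we bound the expected future contribution of the discarded particles by a single second moment (Lemma~\ref{lem:loss}). Two functionals of the configuration then allow us to chain the blocks.

For $(ii)$ we measure heights in units of the minimizer $\lambda$ rather than $\sigma$. This is the Lagrange multiplier method of \cite{Mal15}, with a two-sided constraint. The lower bound uses a tube of width of order $T^{2/5}$ that moves across the strip.

\subsection{Some perspectives}
We do not obtain limit laws, nor the coefficient of $L^{-3}$ in $v_N$. The latter should be the mean at time one of the L\'evy process of \cite{Mai}. We also do not treat discrete-time branching random walks.

\section{Couplings and main propositions}\label{sec:main}
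From now on $N$ is large, and $c,C>0$ denote constants that depend only on $\sigma$, $\xi$ and $A$. We write $\sigma_t=\sigma(t/T)$, and a dot denotes $d/dt$. For a function $\phi$, let $\|\phi\|$ be the sum of its sup norm and its total variation.

\subsection{Monotone couplings}
Write $\mu\prec\nu$ if $\mu([x,\infty))\le\nu([x,\infty))$ for all $x$. We use the following case of \cite[Lemma 2.9]{Mai}, in the form given in \cite[Lemma 3.2]{LM}.

\begin{lemma}\label{lem:coupling}
Let $\cY$ be a BBM whose particles are killed by an adapted rule that never leaves more than $N$ of them. If $\cY_s\prec\cX_s$, the processes can be coupled so that $\cY_t\prec\cX_t$ for all $t\ge s$.
\end{lemma}

In particular, to prove a lower bound we may remove particles or move them down.

\begin{lemma}\label{lem:start}
Let $\eps\in(0,1/2)$ and $\mu=k\delta_0$. With probability tending to $1$ as $t\to\infty$, uniformly in $1\le k\le N$ and $T\ge t$, the configuration $\cX_t$ has at least $\frac14\min(N,ke^{(1/2-\eps)t})$ particles above $-Ct$.
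\end{lemma}
\begin{proof}
The population of a BBM started from one particle, divided by $e^{t/2}$, has an almost surely positive limit \cite[Chapter III]{AN}. The expected number of its particles below $-Ct$ tends to $0$ if $C$ is large. Hence, for any $n\ge 1$, an $n$-BBM started from $\delta_0$ has at least $\min(n,e^{(1/2-\eps)t})$ particles above $-Ct$ with probability $1-o(1)$, uniformly in $n$. Run $k$ independent copies with $n=\lfloor N/k\rfloor$. By Markov's inequality at least half of them succeed with probability $1-o(1)$. Now apply Lemma~\ref{lem:coupling} to their union.
\end{proof}

\subsection{Main propositions and proof of Theorem~\ref{thm:main}}
Suppose first that $L\le T^{2/5}$. Let $q=\dot\sigma/\sigma$, so that $\|q\|\le C/T$, and let
\[
K=1+L^3\|q\|\le C\sqrt L .
\]
A \emph{block} is an interval $[s,t]\subset[0,T]$ with $L^{9/4}\le t-s\le L^3$. Set
\[
m_\ell(s,t)=\int_s^t\sigma_r\big(1+\ell^{-2}\Psi(-\ell^3q_r)\big)\,dr,\qquad m(s,t)=m_a(s,t).
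\]
Thus $m_T=m(0,T)-3\sigma(1)\log L$. We track the configuration through
\begin{align*}
\Phi_t&=\inf\Big\{z\ge\max\cX_t:\sum_{x\in\cX_t}\omega\Big(\frac{x-z}{\sigma_t}\Big)\le1\Big\},& \omega(y)&=(1-y)e^y,\\
\Xi_t&=\sup\Big\{z:\sum_{x\in\cX_t}\chi\Big(\frac{x-z}{\sigma_t}\Big)\ge1\Big\},& \chi(y)&=Le^{y\wedge(-L/3)}\ind_{\{y\ge-2L/3\}}.
\end{align*}
Both extrema are attained when finite, and $\Xi_t$ is monotone for $\prec$. The function $\omega$ increases on $(-\infty,0]$ and satisfies
\begin{equation}\label{eq:omega}
\omega(y-b)\le(1+b)e^{-b}\omega(y),\qquad y\le0\le b.
\end{equation}

\begin{proposition}\label{prop:LB}
Assume $L\le T^{2/5}$.

$(a)$ Let $[s,t]$ be a block. On $\{\Xi_s>-\infty\}$, for $1\le b\le L/200$,
\begin{gather*}
\EE\big[(\Xi_s+m(s,t)-\Xi_t)^+\,\big|\,\cF_s\big]\le CK,\\
\PP\big(\max\cX_t<\Xi_s+m(s,t)-3\sigma_t\log L-Cb\,\big|\,\cF_s\big)\le e^{CK-b}.
\end{gather*}

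$(b)$ If $2L^{9/4}\le t\le \min(L^3,T)$, then $\Xi_t\ge Q(\mu)+m(0,t)-O_\PP(K+\log L)$. The term $\log L$ may be omitted if $\mu=\delta_0$.
\end{proposition}

\begin{proposition}\label{prop:UB}
Assume $L\le T^{2/5}$.

$(a)$ For every block $[s,t]$, $\EE[(\Phi_t-\Phi_s-m(s,t))^+\,|\,\cF_s]\le CK$.

$(b)$ For $s=T-\lfloor L^2\rfloor$, $\max\cX_T\le\Phi_s+m(s,T)-3\sigma(1)\log L+O_\PP(K)$.
\end{proposition}

\begin{proposition}\label{prop:large}
Assume $T^{2/5}\le L\le AT$, and let $1\le k\le N$.

$(a)$ If $\mu=k\delta_0$, then $\PP(\max\cX_T<M_T(k)-CT^{1/5})\to0$, uniformly in $k$.

$(b)$ Let $\mu$ be arbitrary, and mark at most $k$ of its particles, all in $(-\infty,0]$. The probability that $\cX_T$ contains a descendant of a marked particle above $M_T(k)+CT^{1/5}$ is at most $e^{-T^{1/5}}$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main} subject to these propositions]
$(i)$ Let $J=1+\lceil T/L^3\rceil$. Then $KJ\le C(K+T/L^3)$, where $K\le1+CL^3/T$, and $K=1$ for constant $\sigma$.

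Cut $[0,T]$ into $J$ equal intervals. Their length lies in $[L^{5/2}/3,L^3]$. Apply Proposition~\ref{prop:LB}$(b)$ to the first one, the first bound of $(a)$ to the intermediate ones, and the second bound of $(a)$ to the last. Markov's inequality for the sum of the intermediate losses gives the lower bound.

Next cut $[0,T-\lfloor L^2\rfloor]$ into $J$ equal blocks. Proposition~\ref{prop:UB} gives $\max\cX_T\le\Phi_0+m_T+O_\PP(KJ)$. If $\mu=\delta_0$, then $\Phi_0=0$. In general $\Phi_0\le Q(\mu)+3\sigma(0)\log L$, because
\[
\sum_{k\le N}\omega(-\log k-3\log L)\le(1+a)(1+L)L^{-3}\le1.
\]

$(ii)$ Since $k\delta_{x_k}\prec\mu$ for each $k$, the lower bound follows from Proposition~\ref{prop:large}$(a)$. For the upper bound, let $k$ be a power of $2$, mark the initial particles of ranks $k,\dots,2k-1$, and apply $(b)$ after a translation by $x_k$. Then sum over the $O(T)$ values of $k$.
\end{proof}

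\section{Preliminaries on the BBM with barriers}\label{sec:prelim}

\subsection{The variational problem}
\begin{lemma}\label{lem:var}
Let $0<\gamma\le A$ and $0\le\eta\le\gamma$. Then $\cD_{\gamma,\eta}$ has a unique minimizer $\lambda$. With $\cE(u)=\eta+\frac12\int_0^u(1-\sigma^2/\lambda^2)$, the following hold.

$(a)$ $c\le\lambda\le C$, $\ 0\le\cE\le\gamma$, and $\cE(1)=0$.

$(b)$ There is a version of $\lambda'$ with $\|\lambda'\|\le C$, such that $\lambda=\sigma$ where $\lambda'\ne0$, $\cE=\gamma$ where $\lambda'>0$, and $\cE=0$ where $\lambda'<0$.

$(c)$ $\|\cE'\|+\int_0^1|\lambda'-\sigma'|\le C\gamma^{1/3}$.
\end{lemma}
\begin{proof}
We first minimize $\cD=\cD_{\gamma,\eta}$ over positive functions of bounded variation on $(0,1)$. Here $\lambda(0)$ means $\lambda(0+)$, and $\int(\lambda')^+$ is the mass of the positive part $d\lambda^+$ of $d\lambda$.

Truncating $\lambda$ from above at $\max\sigma$ does not increase $\cD$. If $\cD(\lambda)\le\cD(1)$, then $\sup\lambda\ge c$ for a small constant $c\le\min\sigma$. Truncating from below at $c$ then lowers the positive variation by at least as much as it raises $\lambda(0)$. Since $\eta\le\gamma$, this does not increase $\cD$ either. The condition $\eta\le\gamma$ also makes $\cD$ lower semicontinuous under pointwise convergence on $(0,1)$. By Helly's theorem there is a minimizer with values in $[c,\max\sigma]$. It is unique by strict convexity.

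Perturbing $\lambda$ by a constant gives $\cE(1)=0$. Perturbing it by $\pm\eps\ind_{(u,1)}$ gives $0\le\cE(u)\le\gamma$. This proves $(a)$. Perturbing it by $\pm\eps\lambda$ and integrating by parts gives
\begin{equation}\label{eq:slack}
\int(\gamma-\cE)\,d\lambda^++\int\cE\,d\lambda^-=0.
\end{equation}
Let $\cC=\{u\in(0,1):\cE(u)\in\{0,\gamma\}\}$. By \eqref{eq:slack}, $\lambda$ is constant on each component of $(0,1)\setminus\cC$. If $u\in\cC$ and $\cE(u)=\gamma$, then $\lambda$ is non-decreasing near $u$ by \eqref{eq:slack}. Also $\lambda(u-)\ge\sigma(u)\ge\lambda(u+)$, because $\cE$ has a maximum at $u$. So $\lambda$ is continuous at $u$, with value $\sigma(u)$. The case $\cE(u)=0$ is symmetric. Hence $\lambda$ is Lipschitz, and almost everywhere
\[
\lambda'=\sigma'\ind_{\cC},\qquad \cE''=-\sigma\sigma'\lambda^{-2}\ind_{\cC^c}.
\]

Let $I$ be a component of $\{\sigma'>0\}$. On $I$ the function $\cE$ is concave, so $I'=I\cap\{\cE=\gamma\}$ is an interval. By \eqref{eq:slack}, $\lambda'=\sigma'\ind_{I'}$ almost everywhere on $I$. This function has variation at most $\int_I|\sigma''|+2\sup_I|\sigma'|$. Unless $I=[0,1]$, $\sigma'$ vanishes at an end of $I$, and then $\sup_I|\sigma'|\le\int_I|\sigma''|$. The components of $\{\sigma'<0\}$ are treated in the same way. Summing over components gives $(b)$.

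Since $\cE'$ is $C$-Lipschitz and $0\le\cE\le\gamma$, we have $|\cE'|\le C\sqrt\gamma$. Let $I$ now be a component of $(0,1)\setminus\cC$. On $I$ the function $\cE''$ is $C$-Lipschitz. There are three cases.
\begin{itemize}
\item If $|I|\ge\gamma^{1/3}$, second differences with step $\gamma^{1/3}/2$ show that $|\cE''|\le C\gamma^{1/3}$ on $I$.
\item If $|I|<\gamma^{1/3}$ and $\cE''$ vanishes somewhere in $I$, the same bound holds.
\item Otherwise $\cE'$ is strictly monotone on $I$, so $\int_I|\cE''|\le C\sqrt\gamma$. As $\cE'=0$ on $\cC$, such an interval must end at $0$ or $1$.
\end{itemize}
Thus $\int|\cE''|\le C\gamma^{1/3}$, which gives $(c)$.
\end{proof}

\subsection{Barriers and moment formulae}
Let $\lambda_t$ be either $\sigma_t$ or $\lambda(t/T)$, with $\lambda$ as in Lemma~\ref{lem:var}. Put $E_t=0$ in the first case and $E_t=T\cE(t/T)$ in the second. Let $q=\dot\lambda/\lambda$ and $\varrho_t=\sigma_t/\lambda_t$. In both cases
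\[
\|q\|\le C/T,\qquad \dot E=(1-\varrho^2)/2,\qquad \varrho=1\text{ where }q\ne0 .
\]
Given a width $\ell$ and a bounded function $h$, the lower and upper \emph{barriers} $g$, $\bar g$ are defined up to translation by
\[
\dot g=\lambda\Big(\frac{1+\varrho^2}2+h\Big),\qquad \bar g=g+\ell\lambda .
\]
A particle at position $X$ at time $t$ has \emph{height} $Y=(X-g(t))/\lambda_t$. The \emph{strip} is the region $0<Y<\ell$. A subscript $(s,y)$ indicates a start from one particle at height $y$ at time $s$.

Let $V=h+qY$. A particle follows $dY=\varrho\,dW-(\frac{1+\varrho^2}2+V)dt$, where $W$ is a standard Brownian motion. We combine the many-to-one formula with the Girsanov tilt by $\exp(\int\varrho\,dW-\frac12\int\varrho^2)$. For a bounded stopping time $\zeta$ of the path and a functional $F\ge0$ of the path up to $\zeta$, this gives
\begin{equation}\label{eq:mto}
\EE_{s,y}\sum_uF(Y_u)=\bE_{s,y}\Big[e^{y-Y_\zeta-\int_s^\zeta V}F(Y)\Big].
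\end{equation}
The sum runs over the BBM particles stopped at $\zeta$, and under $\bE$,
\begin{equation}\label{eq:sde}
dY=\varrho\,dW-(\dot E+V)\,dt .
\end{equation}

Consider now a BBM killed outside a region. Let $Z=\sum_uF(Y_u(t))$ and $H(r,y)=\EE_{r,y}Z$. The many-to-two formula \cite[Theorem 2.2]{Saw} reads
\begin{equation}\label{eq:mtt}
\EE_{s,y}Z^2=\EE_{s,y}\sum_uF(Y_u(t))^2+\beta_0\EE[\xi(\xi-1)]\int_s^t\EE_{s,y}\sum_uH(r,Y_u(r))^2\,dr.
\end{equation}

\subsection{Brownian motion in an interval with a potential}
Let $\bar p_t(x,y)$ be $e^{\pi^2t/(2w^2)}$ times the density of Brownian motion killed outside $(0,w)$, where $w\ge1$. Let $d(x)=\min(x,w-x)$. We use the following standard bounds:
\begin{gather}
\bar p_t(x,y)\le Cd(x)d(y)(t\wedge w^2)^{-3/2},\label{H1}\\
\bar p_t(x,y)\le Cd(x)d(y)w^{-3}\quad\text{if }|x-y|\ge w/8,\label{H2}\\
\bar p_t(x,y)\ge c\,d(x)d(y)w^{-3}\quad\text{if }t\ge w^2,\label{H3}\\
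\int\bar p_t(x,y)\,dy\le C,\qquad\int\bar p_t(x,y)d(y)\,dy\le Cd(x),\label{H4}\\
\int_0^{2w^3}\bar p_t(x,y)\,dt\le Cd(x)(1+d(y)).\label{H5}
\end{gather}
The first four come from the method of images and the sine expansion. The last follows from \eqref{H1} for $t\ge w^2$, since the Green function of the interval is at most $2d(x)$.

Let $\varphi_x$ be the positive, $L^2$-normalized eigenfunction associated with $\Psi(x)$. Both depend smoothly on $x$. We have $\Psi(0)=-\pi^2/2$ and $\Psi'(x)=-\int y\varphi_x^2\,dy\in(-1,0)$. By reflection, $\Psi(-x)=x+\Psi(x)$. Consequently, for $L\le T^{2/5}$ and every block,
\begin{equation}\label{eq:mlip}
|m_\ell(s,t)-m(s,t)|\le C|\ell-a|,\qquad \ell\in[L/2,3L].
\end{equation}

\begin{lemma}\label{lem:psi}
$(a)$ $|\partial_x\log\varphi_x(y)|\le2$ for all $x\in\mathbb R$ and $y\in(0,1)$.

$(b)$ $|\Psi(x)+\cAi x^{2/3}|\le C$ for $x\ge0$.

$(c)$ For $x,t>0$ and standard Brownian motion $W$ started anywhere,
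\[
\bE\big[e^{-x\int_0^tW};\ W>0\text{ on }[0,t]\big]\le Ce^{-\cAi x^{2/3}t}.
\]
\end{lemma}
\begin{proof}
$(a)$ Let $\psi=\partial_x\log\varphi_x$. Differentiating the eigenvalue equation gives $(\varphi_x^2\psi')'=2(y+\Psi'(x))\varphi_x^2$, and $\varphi_x^2\psi'$ vanishes at $0$ and $1$. Hence
\[
\varphi_x^2(y)|\psi'(y)|\le2\min\Big(\int_0^y\varphi_x^2,\int_y^1\varphi_x^2\Big).
\]
For $x\ge0$, the equation $\varphi_x''=2(xy+\Psi(x))\varphi_x$ shows that $\varphi_x$ is first concave and then convex. It is positive and vanishes at both ends, so it is unimodal. By reflection this also holds for $x<0$. Therefore $|\psi'|\le2$. Since $\int\psi\varphi_x^2=0$, the function $\psi$ vanishes somewhere, and $|\psi|\le2$.

$(b)$ On the half-line, the top Dirichlet eigenvalue of $\frac12\partial_y^2-xy$ is $-\cAi x^{2/3}$, with eigenfunction $\phi(y)=\mathrm{Ai}((2x)^{1/3}y-\mathrm a_1)$. Thus $\Psi(x)\le-\cAi x^{2/3}$. The test function $(1-y)\phi$ gives
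\[
\Psi(x)\ge-\cAi x^{2/3}-\frac12\int_0^1\phi^2\Big/\int_0^1(1-y)^2\phi^2,
\]
and the last ratio is bounded for $x\ge1$. The range $x\le 1$ is clear.

$(c)$ By scaling take $x=1$. The case $t\le2$ is trivial. For $t>2$, let $P_t$ be the killed Feynman--Kac semigroup and write $P_t1=P_1P_{t-2}P_11$. We have $P_11(y)\le Ce^{-y}$, so $P_11\in L^2$. The $L^2$ operator norm of $P_{t-2}$ is $e^{-\cAi(t-2)}$, and $P_1$ is bounded from $L^2$ to $L^\infty$.
\end{proof}

\begin{lemma}\label{lem:kernel}
Let $\theta$ have bounded variation on $[s,t]$. Let
\[
V(r,x)=q_rx+\varrho_r^2w^{-2}\Psi(w^3q_r),\qquad dU=\varrho\,dW-(\theta+V(r,U))\,dr .
\]
For $s\le r<r'\le t$, weight the law of $U$ on $[r,r']$ by $e^{-\int V}$ and restrict it to paths staying in $(0,w)$. Let $p(r,x;r',x')$ be the resulting transition density. Put $\tau=\int_r^{r'}\varrho^2$ and
\[
\kappa=1+w^3\|q\|+w\|\theta\|+\int_s^t\big(\theta^2+w^{-4}+w^2q^2+|q|\big).
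\]
Then $e^{-C\kappa}\le p(r,x;r',x')/\bar p_\tau(x,x')\le e^{C\kappa}$. If $r'-r\le w^2$, the weighted path measure is within a factor $e^{C\kappa}$ of the law of $x+\int\varrho\,dW$, restricted in the same way.
\end{lemma}
\begin{proof}
We first remove the drift. Since $\varrho=1$ where $q\ne0$, we have $(\theta+V)/\varrho^2=D+qU$, with $D=\theta/\varrho^2+w^{-2}\Psi(w^3q)$. The logarithm of the Girsanov density with respect to the driftless process is
\[
-\int(D+qU)\,dU-\frac12\int(\theta+V)^2\varrho^{-2}.
\]
On paths in $(0,w)$ we have $|V|\le C(w^{-2}+w|q|)$, so the second term is $O(\kappa)$. By It\^o's formula the first integral equals
\[
\Big[DU+\tfrac12qU^2\Big]_r^{r'}-\int U\,dD-\frac12\int U^2\,dq-\frac12\int q\varrho^2 .
\]
This is also $O(\kappa)$, because $\|D\|\le C(\|\theta\|+w^{-2}+w\|q\|)$.

After a time change and a scaling, we are left with standard Brownian motion in $(0,1)$ and the potential $\tilde q_rx+\Psi(\tilde q_r)$, where $\|\tilde q\|\le\kappa$. This potential is $O(\kappa)$. That proves the second claim, and the first for rescaled durations at most $2$.

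Let $\tilde p$ be the rescaled kernel. If $\tilde q$ is a step function, use the eigenvalue equation on each step and Lemma~\ref{lem:psi}$(a)$ at each jump. This gives
\[
\int\tilde p(r,x;r',x')\varphi_{\tilde q_{r'}}(x')\,dx'=e^{O(\kappa)}\varphi_{\tilde q_r}(x).
\]
By Lemma~\ref{lem:psi}$(a)$ again, both eigenfunctions may be replaced by $\varphi_0$. Approximation by step functions extends the resulting bounds to general $\tilde q$.

For a duration larger than $2$, the kernels over the first and last unit of time equal $e^{O(\kappa)}\varphi_0\otimes\varphi_0$, by \eqref{H1} and \eqref{H3}. By the Chapman--Kolmogorov equation, so does the whole kernel. Comparing with \eqref{H1} and \eqref{H3} finishes the proof.
\end{proof}

\section{Moment estimates on the BBM with barriers}\label{sec:moments}

\subsection{The case $L\le T^{2/5}$}\label{sec:small}
Fix a block $[s,t]$ and $\ell\in[0.99L,3L]$. Take $\lambda=\sigma$ and $h=\ell^{-2}\Psi(\ell^3q)$, and kill the BBM outside the strip. The identity $\Psi(-x)=x+\Psi(x)$ gives
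\[
\bar g(t)-\bar g(s)=m_\ell(s,t).
\]
Whenever $L\le T^{2/5}$, the symbols $\lesssim$ and $\asymp$ hide factors $e^{CK}$. We take $w=\ell$ in $\bar p$ and $d$. Lemma~\ref{lem:kernel} applies with $\theta=0$ and $\kappa\le CK$. By \eqref{eq:mto}, the mean density at $(r',y')$ of the descendants of a particle at $(r,y)$ is
\begin{equation}\label{eq:G}
G(r,y;r',y')\asymp e^{y-y'}\bar p_{r'-r}(y,y').
\end{equation}

Assume $\ell\le a$ in the next two lemmas. Let $\ell'=\ell-3\log\ell$, and define
\begin{align*}
\bulk&=\sum_uLe^{Y_u(t)-\ell}\,\ind_{\{L/3\le\ell-Y_u(t)\le L/2\}},\\
\tip&=\#\{u:\ Y_u<\ell'\text{ on }[t-\ell^2,t],\ Y_u(t)\in[\ell'-2,\ell'-1]\}.
\end{align*}

\begin{lemma}[First and second moments]\label{lem:Z}
Let $Z$ be $\bulk$ or $\tip$, and let $H(r,y)=\EE_{r,y}Z$. For $x,y\in(0,\ell)$ and $r\in[s,t]$,
\[
H(s,x)\asymp d(x)e^{x-\ell},\qquad \EE_{s,x}Z^2\lesssim d(x)e^{x-\ell},\qquad H(r,y)\lesssim e^{3y/2-\ell}.
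\]
\end{lemma}
\begin{proof}
In both cases the summands are at most $1$, so the first term of \eqref{eq:mtt} is at most $H(s,x)$.

For $\bulk$, the summand at height $y$ is at most $Cd(y)e^{y-\ell}$. By \eqref{eq:G} and \eqref{H4},
\begin{equation}\label{eq:Hb}
H(r,y)\lesssim d(y)e^{y-\ell}
\end{equation}
for all $r$. By \eqref{H3} the reverse bound holds at $r=s$. By \eqref{H5}, the times $r$ at which \eqref{eq:Hb} holds contribute to the integral in \eqref{eq:mtt}
\begin{equation}\label{eq:off}
\lesssim d(x)e^{x-\ell}\int_0^\ell e^{y-\ell}d(y)^2(1+d(y))\,dy\lesssim d(x)e^{x-\ell}.
\end{equation}
This settles the case of $\bulk$.

For $\tip$, let $d'(y)=\min(y,\ell'-y)^+$. On $[t-\ell^2,t]$ particles are also killed at height $\ell'$. By the last claim of Lemma~\ref{lem:kernel}, \eqref{eq:G} holds on this interval with $\bar p$ taken for the width $\ell'$. Since $e^{-\ell'}=\ell^3e^{-\ell}$, we get $H(t-\ell^2,y)\asymp d'(y)e^{y-\ell}$. As before, \eqref{eq:Hb} follows for $r\le t-\ell^2$, with the reverse bound at $r=s$. So \eqref{eq:off} applies to these times.

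Let $r=t-\tau$ with $\tau\le\ell^2$. By \eqref{H1} and \eqref{H4},
\[
H(r,y)\lesssim e^{y-\ell'}\min\big(1,d'(y)\tau^{-3/2}\big).
\]
For $y>\ell/2$ this is $\lesssim e^{3y/2-\ell}$. For $y\le\ell/2$, \eqref{H2} gives $H(r,y)\lesssim ye^{y-\ell}$. This proves the third claim.

By \eqref{H1}, and the Markov property at time $t-\ell^2$ when $\tau<\ell^2/2$, the mean density of surviving particles at $(r,y)$ is
\[
\lesssim e^{x-y}d(x)\ell^{-3}\big(d'(y)+\ell\ind_{\{\tau\ge\ell^2/2\}}\big).
\]
These times therefore contribute to \eqref{eq:mtt}
\[
\lesssim d(x)e^{x-\ell}\int_0^{\ell'}\!\!\int_0^{\ell^2}e^{y-\ell'}\big(d'(y)+\ell\ind_{\{\tau\ge\ell^2/2\}}\big)\min\big(1,d'(y)^2\tau^{-3}\big)\,d\tau\,dy .
\]
The double integral is bounded by a constant.
\end{proof}

For initial heights $y_i\in[1,\ell-1]$ at time $s$, define
\begin{equation}\label{eq:Gamma}
\Gamma=\sum_id(y_i)e^{y_i-\ell},\qquad \Lambda=\begin{cases}1&\text{if all }y_i\ge\ell/4,\\ \ell^6&\text{otherwise.}\end{cases}
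\end{equation}

\begin{lemma}\label{lem:S}
Let $S_r=\sum_ue^{3Y_u(r)/4}$. If $\Gamma\ge1$, then $\EE S_r^2\lesssim\Lambda\Gamma^2e^{2\ell}\ell^{-6}$ for all $r\in[s,t]$.
\end{lemma}
\begin{proof}
For $r'\le r$, \eqref{eq:G} gives $\EE_{r',y}S_r\lesssim e^y\int\bar p_{r-r'}(y,y')e^{-y'/4}\,dy'$. This is always $\lesssim e^y$. If $y\ge\ell/4$, use \eqref{H2} for $y'\le\ell/8$ and \eqref{H4} for $y'>\ell/8$. We obtain
\[
\EE_{r',y}S_r\lesssim e^y\big((1+d(y))\ell^{-3}+\ind_{\{y<\ell/4\}}\big).
\]
Hence $(\EE S_r)^2\lesssim\Lambda\Gamma^2e^{2\ell}\ell^{-6}$. The variance is additive over the initial particles. By \eqref{eq:mtt}, \eqref{H4} and \eqref{H5}, it is
\[
\lesssim\sum_ie^{y_i}\Big[e^{\ell/2}+d(y_i)\int_0^\ell(1+d(y))e^y\big((1+d(y))^2\ell^{-6}+\ind_{\{y<\ell/4\}}\big)dy\Big].
\]
This is $\lesssim\Gamma e^{2\ell}\ell^{-6}$.
\end{proof}

For any strip, final time $t$ and function $F\ge0$, define
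\begin{equation}\label{eq:R}
R(r,y)=\EE_{r,y}\Big[\#\{\text{particles killed at }\bar g\text{ by time }t\}+\sum_uF(Y_u(t))\Big],
\end{equation}
for the BBM killed outside the strip. We set $R(r,y)=0$ for $y\le0$.

\begin{lemma}[Killed particles]\label{lem:R}
For $F(y)=\omega(y-\ell)$ and $r\in[s,t]$,
\[
R(r,y)\lesssim e^{y-\ell}\big(1+d(y)+\ell\ind_{\{r>t-\ell^2\}}\big).
\]
\end{lemma}
\begin{proof}
Apply \eqref{eq:mto} at the exit time of the strip, and cut $[r,t]$ at the times $r+i\ell^2$. In the strip $|V|\le CK\ell^{-2}$, so the piece containing the exit time contributes a factor $\lesssim1$. By \eqref{H1}, the first part of $R$ is
\[
\lesssim e^{y-\ell}\Big(1+\sum_{1\le i\le C\ell}\int\bar p_{i\ell^2}(y,y')\,dy'\Big)\lesssim e^{y-\ell}(1+d(y)).
\]
The second part is $\lesssim\ell e^{y-\ell}\int\bar p_{t-r}(y,y')\,dy'$. Conclude by \eqref{H1} if $t-r\ge\ell^2$, and by \eqref{H4} otherwise.
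\end{proof}

\subsection{The case $T^{2/5}\le L\le AT$}\label{sec:big}
Let $\lambda$ be the minimizer used in $M_T(k)$. Then $0\le E\le L$, $E_0=\log k$ and $E_T=0$. We use two choices of $h$, both of the form
\begin{equation}\label{eq:hform}
h=\ell q^--\cAi|q|^{2/3}+O(T^{-4/5}).
\end{equation}
Suppose that $|\ell-L|$ and $t_0$ are $O(T^{1/5})$. Since $\ell\lambda q^-+\ell\dot\lambda=\ell(\dot\lambda)^+$, integration of the derivative of $\bar g$ gives
\begin{equation}\label{eq:gbar}
\bar g(T)-\bar g(t_0)=M_T(k)-\lambda_0\log k+O(T^{1/5}).
\end{equation}

\begin{lemma}[Killed particles]\label{lem:Rbig}
Let $\ell\in[L,2L]$, $h=\ell q^--\cAi|q|^{2/3}$, $t=T$ and $F=0$. Then $R(r,y)\le e^{y-\ell+CT^{1/5}}$.
\end{lemma}
\begin{proof}
In the strip,
\[
V=q^+Y+q^-(\ell-Y)-\cAi|q|^{2/3}\ge-\cAi|q|^{2/3}.
\]
Cut $[r,T]$ into $n=\lceil T^{1/5}\rceil$ intervals of equal length $\delta\le T^{4/5}$. Let $o_I$ be the oscillation of $q$ on such an interval $I$. We claim that, from any height at the start of $I$,
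\begin{equation}\label{eq:piece}
\bE\big[e^{-\int_IV};\ 0<Y<\ell\text{ on }I\big]\le C\exp(C\delta\,o_I^{2/3}).
\end{equation}
Let $q_*=\inf_I|q|$ if $q$ has constant sign on $I$, and $q_*=0$ otherwise. Then $|q|\le q_*+o_I$ on $I$, which proves \eqref{eq:piece} when $q_*=0$.

Suppose $q\ge q_*>0$ on $I$. Then $\lambda=\sigma$ on $I$, and \eqref{eq:sde} gives $d(\sigma Y)=\sigma\,dW+\cAi\sigma q^{2/3}dt$. The total drift is $O(T^{2/15})$. So there is a process $\widetilde W$ with $d\widetilde W=\sigma\,dW$ and $0\le\widetilde W-\sigma Y\le CT^{2/15}$. Let $\sigma_-$ and $\sigma_+$ be the extreme values of $\sigma_t$ on $I$. On the event in \eqref{eq:piece}, we have $\widetilde W>0$ and
\[
\int_IqY\,dt\ge q_*\sigma_+^{-3}\int_I\widetilde W\sigma_t^2\,dt-C.
\]
A time change and Lemma~\ref{lem:psi}$(c)$ bound the expectation of $e^{-\int_I qY}$ on this event by
\[
C\exp\big(-\cAi q_*^{2/3}\delta\,\sigma_-^2/\sigma_+^2\big)\le C'\exp(-\cAi q_*^{2/3}\delta).
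\]
Here we used $\delta T^{-2/3}\cdot\delta/T\le1$. This gives \eqref{eq:piece}. If $q\le-q_*<0$, the same argument applies to $\ell-Y$, since $d(\sigma(\ell-Y))=-\sigma\,dW-\cAi\sigma|q|^{2/3}dt$.

The interval containing the exit time contributes a factor at most $e^{CT^{2/15}}$. By H\"older's inequality, $\delta\sum_Io_I^{2/3}\le\delta n^{1/3}\|q\|^{2/3}\le CT^{1/5}$. Multiply the bounds \eqref{eq:piece}, sum over the $n$ possible exit intervals, and use \eqref{eq:mto}.
\end{proof}

For the lower bound, let $w=T^{2/5}/2$ and $\ell\in[L-w,L]$. Take
\[
h=(\ell-w)q^-+\varrho^2w^{-2}\Psi(w^3q),\qquad U=Y-(\ell-w)(1-E/L).
\]
Since $\Psi(w^3q)=w^3q^-+\Psi(w^3|q|)$, Lemma~\ref{lem:psi}$(b)$ shows that \eqref{eq:hform} holds. The \emph{tube} is the region $0<U<w$. It is contained in the strip.

\begin{lemma}[First moment in the tube]\label{lem:tube}
For the BBM killed outside the tube and $r\le r'\le T$,
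\[
\EE_{r,y}\sum_ue^{Y_u(r')}\le e^{y+CT^{1/5}}.
\]
If $r\le T/2$ and the starting point has $U\in[1,w-1]$, then
\[
\EE_{r,y}\,\#\{u:Y_u(T)\in[\ell-2,\ell-1]\}\ge e^{y-\ell-CT^{1/5}}.
\]
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:var}$(b)$, $Y=U$ where $q>0$, and $Y=U+\ell-w$ where $q<0$. Hence $V=qU+\varrho^2w^{-2}\Psi(w^3q)$. By \eqref{eq:sde}, $U$ is the process of Lemma~\ref{lem:kernel} with $\theta=\eps\dot E$, where $\eps=1-(\ell-w)/L\le2w/L$.

Lemma~\ref{lem:var}$(c)$ gives $\|\dot E\|\le C(L/T)^{1/3}$. Integration by parts gives $\int\dot E^2\le2L\|\dot E\|$. Therefore
\[
w\|\theta\|+\int\theta^2\le Cw^2L^{-2/3}T^{-1/3}\le CT^{1/5}.
\]
Also $w^3\|q\|\le CT^{1/5}$, so $\kappa\le CT^{1/5}$. At time $T$ we have $Y=U+\ell-w$. Both claims now follow from \eqref{eq:mto}, Lemma~\ref{lem:kernel}, \eqref{H3} and \eqref{H4}.
\end{proof}

\section{Lower bound on the maximum of the $N$-BBM}\label{sec:LB}

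\subsection{The cost of selection}
We work in the setting of Section~\ref{sec:small}, with
\[
1\le b\le L/200,\qquad \ell=a-2b .
\]
Start at time $s$ from at most $N$ particles with heights in $[1,\ell-1]$, and recall \eqref{eq:Gamma}. Let $\cY$ be the process in which particles are killed outside the strip and, in addition, only the $N$ highest are kept. For $Z=\bulk$ or $\tip$, let $Z^N$ be the part of $Z$ due to particles of $\cY$.

\begin{lemma}\label{lem:loss}
$\PP(Z^N<1)\lesssim\Gamma^{-1}+\Lambda\Gamma e^{-2b}$.
\end{lemma}
\begin{proof}
We may assume $\Gamma\ge e^{CK}$ for a large constant $C$, since otherwise the bound is trivial. By the branching property, $\EE[Z-Z^N]$ is at most the expected sum of $H(r,y)$ over the points $(r,y)$ at which particles of $\cY$ are discarded by selection.

Suppose that a particle of $\cY$ at height $y$ has $\xi$ children at time $r$, and that this triggers selection. Let $y_*$ be the lowest height among the $N$ particles kept. At most $\xi-1$ particles are discarded, all at height at most $y_*$. There were at most $N-1$ other particles, so some child is kept, and $y_*\le y$. Summing over the kept particles gives
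\[
Ne^{3y_*/4}\le S_{r-}+\xi e^{3y/4}.
\]
By the last bound of Lemma~\ref{lem:Z}, the sum of $H$ over the discarded particles is
\[
\lesssim\xi e^{3y_*/2-\ell}\le\frac{e^{-\ell}}N\,\xi e^{3y/4}\big(S_{r-}+\xi e^{3y/4}\big).
\]
Each particle branches at rate $\beta_0$, $\EE\xi^2<\infty$, and $\sum_ue^{3Y_u(r)/2}\le S_r^2$. Taking compensators and applying Lemma~\ref{lem:S}, we get
\[
\EE[Z-Z^N]\lesssim\frac{e^{-\ell}}N\int_s^t\EE S_r^2\,dr\lesssim\Lambda\Gamma^2\frac{e^\ell}{N\ell^3}\lesssim\Lambda\Gamma^2e^{-2b}.
\]
By Lemma~\ref{lem:Z}, $\EE Z\asymp\Gamma$ and $\operatorname{Var}Z\lesssim\Gamma$. In particular $\EE Z\ge4$. If $Z^N<1$, then either $Z<\EE Z/2$ or $Z-Z^N>\EE Z/4$. Chebyshev's and Markov's inequalities conclude the proof.
\end{proof}

Suppose that $\cY_s\prec\cX_s$, and couple the processes by Lemma~\ref{lem:coupling}. Then
\begin{equation}\label{eq:imply}
\begin{aligned}
\bulk^N\ge1&\ \Longrightarrow\ \Xi_t\ge\bar g(t),\\
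\tip^N\ge1&\ \Longrightarrow\ \max\cX_t\ge\bar g(t)-3\sigma_t\log L-C.
\end{aligned}
\end{equation}

\subsection{Proof of Proposition~\ref{prop:LB}}
$(a)$ Measure depths below $\Xi_s$ in units of $\sigma_s$. Remove the particles of depth greater than $2L/3$, and lower those of depth less than $L/3$ to depth $L/3$. This does not change the sum of $\chi$. Each term of that sum is at most $Le^{-L/3}\le1$, so we can remove further particles until it lies in $[1,2]$. Call the resulting configuration $\nu$.

Start $\cY$ from $\nu$, with $\bar g(s)=\Xi_s-b\sigma_s$. All heights lie in $[\ell/4,\ell-L/4]$, so $\Lambda=1$ and $ce^b\le\Gamma\le Ce^b$. By \eqref{eq:mlip}, $\bar g(t)\ge\Xi_s+m(s,t)-Cb$. Lemma~\ref{lem:loss} and \eqref{eq:imply} give the bound on $\max\cX_t$. With $\Delta=(\Xi_s+m(s,t)-\Xi_t)^+$, they also give
\begin{equation}\label{eq:tail}
\PP(\Delta>Cb\,|\,\cF_s)\le e^{CK-b},\qquad1\le b\le L/200.
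\end{equation}

For larger deviations a crude bound suffices. The configuration $\nu$ has at least $e^{L/3}/L$ particles, and the population of an $N$-BBM never decreases. So for the $N$-BBM started from $\nu$, the functional $\Xi_t$ is at least the position of the lowest particle. Moreover, for any initial configuration,
\begin{equation}\label{eq:crude}
\PP\big(\text{some lineage has displacement larger than }x\text{ over }[s,t]\big)\le2Ne^{L^3/2}e^{-cx^2/L^3}.
\end{equation}
Hence $\EE[\Delta^2|\cF_s]\le CL^6$. Integrate \eqref{eq:tail}, and use the Cauchy--Schwarz inequality on $\{\Delta>CL/200\}$. Since $K\le C\sqrt L$, this yields $\EE[\Delta|\cF_s]\le CK$.

$(b)$ By monotonicity and translation we may take $\mu=k\delta_0$. Let $B$ be a large constant. Put $b=BK$ if $k=1$, and $b=B(K+\log L)$ otherwise. Let
\[
t_0=8b,\qquad y=\max(1,\ell-1-\log k),\qquad n=\lceil e^{b+\ell-y}\rceil .
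\]
Then $n\le2e^{b+1}k\le ke^{2b}/4$. Also $n\le N/4$: this is clear for $k=1$, and otherwise $n\le2e^{b+\ell}=2NL^3e^{-b}$. By Lemma~\ref{lem:start} with $\eps=1/4$, we have $\cX_{t_0}\succ n\delta_{-Cb}$, with probability close to $1$ if $B$ is large.

On the block $[t_0,t]$, place the strip so that these $n$ particles have height $y$. Then $\bar g(t_0)\ge\sigma(0)\log k-Cb$ and $e^b\le\Gamma\le2d(y)e^b$. By Lemma~\ref{lem:loss},
\[
\PP(\bulk^N<1)\le e^{CK-b}\Lambda\,d(y).
\]
Here $\Lambda d(y)=1$ if $k=1$, and $\Lambda d(y)\le\ell^7$ in any case. So this probability is small for large $B$. Finally $|m(0,t_0)|\le Cb$, and \eqref{eq:imply} and \eqref{eq:mlip} complete the proof.\qed

\subsection{Proof of Proposition~\ref{prop:large}$(a)$}
Let $b=BT^{1/5}$ with $B$ a large constant, and use the tube of Section~\ref{sec:big} with $\ell=L-2b$. Let $\varrho_0\in(0,1]$ be a constant lower bound for $\varrho$. Set
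\[
t_0=8b/\varrho_0^2,\qquad y=1+(\ell-2)(1-E_{t_0}/L),\qquad n=\lceil e^{b+\ell-y}\rceil .
\]
The point $(t_0,y)$ has $U\in[1,w-1]$, and $\ell-y=1+(\ell-2)E_{t_0}/L=\log k+O(b)$.

We have $\log n\le b+2+\min(\ell,E_{t_0})$ and $E_{t_0}\le\log k+(1-\varrho_0^2)t_0/2$. Hence
\[
n\le\tfrac14\min\big(N,ke^{(1/2-\varrho_0^2/4)t_0}\big).
\]
By Lemma~\ref{lem:start}, $\cX_{t_0}\succ n\delta_{-Ct_0}$ with probability tending to $1$. Place the strip so that these particles have height $y$. By \eqref{eq:gbar}, $\bar g(T)=M_T(k)+O(b)$.

Run the BBM from these $n$ particles and kill it outside the tube. Let $Z$ be the number of particles with $Y_u(T)\in[\ell-2,\ell-1]$. Lemma~\ref{lem:tube} gives $\EE Z\ge e^{b-CT^{1/5}}$ and $H(r,y')\le e^{y'-\ell+CT^{1/5}}$. Since $e^{2(y'-\ell)}\le e^{y'-\ell}$ in the tube, \eqref{eq:mtt} and Lemma~\ref{lem:tube} give $\operatorname{Var}Z\le e^{b+CT^{1/5}}$.

Heights in the tube are positive. By Lemma~\ref{lem:tube} again, the expected number of particles ever present is at most
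\[
CTne^{y+CT^{1/5}}\le Ne^{-b+C'T^{1/5}}.
\]
The constants in these moment bounds do not depend on $B$. For $B$ large, with probability tending to $1$, we thus have $Z\ge1$ and the population never exceeds $N$. On this event, adding selection does not alter the process. Lemma~\ref{lem:coupling} then gives $\max\cX_T\ge\bar g(T)-C$.\qed

\section{Upper bound on the maximum of the $N$-BBM}\label{sec:UB}

\subsection{Last visit to the lower barrier}
Consider one of the strips of Section~\ref{sec:moments} on an interval $[s,t]$. In each case $|\dot g|\le C$. Let $F\ge0$ be non-decreasing on $(-\infty,\ell)$, and let $R$ be as in \eqref{eq:R}. Let $s=r_0<\dots<r_n=t$ be equally spaced, with $n=\lceil t-s\rceil$.

\begin{lemma}\label{lem:last}
Mark some particles of the $N$-BBM at time $s$, with heights $y_i<\ell$. Let $\mathcal H$ be the event that one of their descendants in the $N$-BBM reaches $\bar g$ by time $t$. Let $\Sigma$ be the sum of $F(Y_u(t))$ over their descendants in $\cX_t$. Then, conditionally on $\cF_s$,
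\[
\PP(\mathcal H)+\EE[\Sigma;\mathcal H^c]\le\sum_iR(s,y_i)+NF(0)+CN\sum_{j=1}^n\Big(e^{-\ell}+\sup_{0<y<\ell}e^{-2y}R(r_j,y)\Big).
\]
\end{lemma}
\begin{proof}
Follow each lineage until it reaches $\bar g$, or else until time $t$. Give it weight $1$ in the first case and $F(Y_u(t))$ in the second. The left side is at most the expected total weight.

Lineages that end at a height $\le0$ have total weight at most $NF(0)$. Lineages whose height is always positive are accounted for by $\sum_iR(s,y_i)$. Any other lineage has a last visit to the heights $(-\infty,0]$, in some interval $[r_{j-1},r_j)$. Its ancestor at time $r_{j-1}$ is one of at most $N$ particles.

Fix such an ancestor, and let its descendants evolve without selection. For a descendant $u$ at time $r_j$, let $\Delta_u$ be the oscillation of its position on $[r_{j-1},r_j]$. By the many-to-one formula, $\EE\sum_ue^{C'\Delta_u}$ is bounded for each constant $C'$. After a visit to $(-\infty,0]$, the height stays below $C(1+\Delta_u)$ until time $r_j$.

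The expected number of such lineages that reach height $\ell$ by time $r_j$ is therefore at most $Ce^{-\ell}$. The remaining ones are in the strip at time $r_j$, and they do not return to its lower barrier. By the branching property, their expected weight is at most
\[
\EE\sum_ue^{2C(1+\Delta_u)}\cdot\sup_{0<y<\ell}e^{-2y}R(r_j,y).
\]
Sum over the ancestors and over $j$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:UB}}
$(a)$ Let $1\le b\le L$. Use the strip of Section~\ref{sec:small} with $\ell=a+b$ and $\bar g(s)=\Phi_s+b\sigma_s$. Mark all particles and take $F(y)=\omega(y-\ell)$. By \eqref{eq:omega}, $\sum_iF(y_i)\le(1+b)e^{-b}$. Since $1+d(y)\le1+\ell-y$, Lemmas~\ref{lem:R} and~\ref{lem:last} give
\[
\PP(\mathcal H)+\EE[\Sigma;\mathcal H^c]\lesssim(1+b)e^{-b}+NL^3e^{-\ell}=(2+b)e^{-b}.
\]
On $\mathcal H^c\cap\{\Sigma\le1\}$ we have $\Phi_t\le\bar g(t)$. With $\Delta=(\Phi_t-\Phi_s-m(s,t))^+$, it follows from \eqref{eq:mlip} that
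\[
\PP(\Delta>Cb\,|\,\cF_s)\le e^{CK-b/2},\qquad1\le b\le L.
\]
At all times $\max\cX_r\le\Phi_r\le\max\cX_r+CL$. So \eqref{eq:crude} gives $\EE[\Delta^2|\cF_s]\le CL^6$. We conclude as in Proposition~\ref{prop:LB}$(a)$.

$(b)$ We use the classical tail bound for the maximum $M_n$ at time $n$ of the BBM with $\sigma\equiv1$, without selection and started from $\delta_0$:
\begin{equation}\label{eq:bramson}
\PP\big(M_n\ge n-\tfrac32\log n+z\big)\le C(1+z)e^{-z},\qquad n\in\mathbb N,\ z\ge0.
\end{equation}
It goes back to Bramson \cite{Bra}. Versions for general branching random walks, which apply to the BBM at integer times, are in \cite{Aid} and \cite[Section 4]{Mal16}.

Let $n=\lfloor L^2\rfloor$. Condition on $\cF_s$ and translate so that $\Phi_s=0$. The positions at time $s$ then satisfy $x_i\le0$ and $\sum_i\omega(x_i/\sigma_s)\le1$. A descendant $u$ of the $i$th particle has position
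\[
X_u(T)=x_i+\int_s^T\sigma_r\,dr+\int_0^n\sigma_{s+r}\,d\widehat W_u(r),
\]
where $\widehat W$ is a BBM with unit variance and drift $-1$, started from $0$.

Without selection, $\sum_ue^{\widehat W_u(r)}$ is a martingale. Consider a particle alive at time $s+j$, with $j<n$ an integer. By Doob's inequality, the probability that $\widehat W$ later rises by $2L$ along one of its lines of descent is at most $e^{-2L}$. The probability that $\widehat W$ moves by $L$ along one of them within one unit of time is at most $Ce^{-cL^2}$. There are at most $nN$ such particles in the $N$-BBM. Hence, with probability $1-o(1)$, every $u$ alive at time $T$ satisfies
\[
\widehat W_u(n)-3L\le\widehat W_u(r)\le2L,\qquad0\le r\le n.
\]
On this event, integration by parts gives
\begin{align*}
\int_0^n\sigma_{s+r}\,d\widehat W_u(r)&=\sigma_s\widehat W_u(n)+\int_0^n\dot\sigma_{s+r}\big(\widehat W_u(n)-\widehat W_u(r)\big)dr\\
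&=\sigma_s\widehat W_u(n)+O\Big(K+\frac KL|\widehat W_u(n)|\Big).
\end{align*}
If $\widehat W_u(n)\le-L$, this is at most $-cL$, and $u$ satisfies the required bound. Otherwise $|\widehat W_u(n)|\le2L$, and the error term is $O(K)$.

By \eqref{eq:bramson} and \eqref{eq:omega}, for $b\ge0$, the probability that $x_i/\sigma_s+\widehat W_u(n)\ge b-\frac32\log n$ for some $i$ and $u$ is at most
\[
C\sum_i\omega(x_i/\sigma_s-b)\le C(1+b)e^{-b}.
\]
Finally, $\frac32\sigma_s\log n=3\sigma(1)\log L+O(1)$ and $m(s,T)=\int_s^T\sigma_r\,dr+O(K)$.\qed

\subsection{Proof of Proposition~\ref{prop:large}$(b)$}
Let $b=BT^{1/5}$. Use the strip of Lemma~\ref{lem:Rbig} with $\ell=L+b$ and $\bar g(0)=\lambda_0(\log k+b)$. The marked particles have heights at most $\ell-\log k-b$. Lemmas~\ref{lem:Rbig} and~\ref{lem:last}, with $F=0$, give
\[
\PP(\mathcal H)\le\big(e^{-b}+CNTe^{-\ell}\big)e^{CT^{1/5}}\le e^{-T^{1/5}}
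\]
if $B$ is large. By \eqref{eq:gbar}, $\bar g(T)=M_T(k)+O(T^{1/5})$.\qed

\section{Proofs of complementary results}\label{sec:compl}

\begin{proof}[Proof of Corollary~\ref{cor:regimes}]
$(i)$ Since $\Psi(x)=-\pi^2/2+O(|x|)$, we have $m_T=v(1)T(1-\pi^2/(2a^2))+O(L)$. Moreover $a^{-2}=L^{-2}-6L^{-3}\log L+o(L^{-3})$, and $L\le T/L^3$. Now apply Theorem~\ref{thm:main}$(i)$.

$(ii)$ We have $m_T=v(1)T+T^{1/3}f(aT^{-1/3})-3\sigma(1)\log L$, with $a=\alpha T^{1/3}+\log T+O(1)$. Expand the smooth function $f$ at $\alpha$.

$(iii)$ Suppose $L\le T^{2/5}$. By Lemma~\ref{lem:psi}$(b)$, $\Psi(-x)=x^+-\cAi|x|^{2/3}+O(1)$ for all real $x$. Substituting this in $m_T$ produces an error $O(T/L^2+\log L)=o(T^{1/3})$. The error in Theorem~\ref{thm:main}$(i)$ is also $o_\PP(T^{1/3})$.

Suppose $L\ge T^{2/5}$, and let $\gamma=L/T\to0$. By Lemma~\ref{lem:var}$(c)$, $\sup|\lambda-\sigma|+\int|\lambda'-\sigma'|\le C\gamma^{1/3}$, uniformly in $k$. Since $(\lambda+\sigma^2/\lambda)/2\ge\sigma$ and $\eta\le\gamma$,
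\[
\cD_{\gamma,\eta}(\sigma)-C\gamma^{4/3}\le\cD_{\gamma,\eta}(\lambda)\le\cD_{\gamma,\eta}(\sigma)=\eta\sigma(0)+\gamma\int_0^1(\sigma')^++v(1).
\]
Also $\int\lambda^{1/3}|\lambda'|^{2/3}\to\int\sigma^{1/3}|\sigma'|^{2/3}$, uniformly in $k$. Now apply Theorem~\ref{thm:main}$(ii)$.

$(iv)$ The function $\gamma\mapsto\min\cD_{\gamma,0}$ is concave, hence continuous on $(0,\infty)$. By Theorem~\ref{thm:main}$(ii)$, it remains to identify it with the stated supremum. Let $\lambda$ be the minimizer, let $\nu$ be admissible, and put $\cE_\nu(u)=\frac12\int_0^u(1-\nu^2/\sigma^2)$. Then
\[
\nu\le\frac{\lambda\nu^2}{2\sigma^2}+\frac{\sigma^2}{2\lambda}=\frac12\Big(\lambda+\frac{\sigma^2}\lambda\Big)-\lambda\cE_\nu'.
\]
Integrating by parts and using $0\le\cE_\nu\le\gamma$ gives $\int\nu\le\cD_{\gamma,0}(\lambda)$. By Lemma~\ref{lem:var}, the choice $\nu=\sigma^2/\lambda$ is admissible and gives equality.
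\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:speed}]
For each $N$, choose $T=T(N)\ge L^4$ so large that $|\max\cX_T/T-v_N|\le L^{-3}$ with probability at least $1/2$, starting from $N\delta_0$. Here $Q(N\delta_0)=L\le T/L^3$. Corollary~\ref{cor:regimes}$(i)$ with $\sigma\equiv1$ then shows that
\[
L^3\Big(v_N-1+\frac{\pi^2}{2L^2}-\frac{3\pi^2\log L}{L^3}\Big)
\]
is bounded as $N\to\infty$.
\end{proof}

\end{document}
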